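\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Cones and negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $d\ge 6$ there are smooth surfaces of degree $d$ in
$\PP^3$ carrying a K\"ahler metric of negative holomorphic sectional curvature.
This strengthens the theorem of Ciliberto and Zaidenberg on hyperbolic surfaces
in its whole range of degrees. The proof uses a degeneration to a union of two
surfaces with finitely many conical points.
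\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
For which $d$ can a smooth surface of degree $d$ in $\PP^3$ be negatively curved?
By this we mean that it carries a K\"ahler metric of negative holomorphic
sectional curvature. The Ahlfors--Schwarz lemma shows that such a surface is
Kobayashi hyperbolic. This rules out $d\le 4$, where there are rational curves.

Much is known about hyperbolicity itself. Examples were given in all degrees
$d\ge 8$ in \cite{SZ} and in degree $6$ in \cite{Du}. Ciliberto and Zaidenberg
\cite{CZ} completed the range $d\ge 6$ by degenerating to scrolls. A general
surface has since been shown to be hyperbolic for $d\ge 18$ \cite{XZ} and for
$d\ge 15$ \cite{CHLX}, and a recent preprint of Guo, Hou and Xie
\cite[Theorem 1.4]{GHX} covers all $d\ge 5$.

These results do not provide a negatively curved metric. Indeed, Demailly
\cite[\S 8]{De} found hyperbolic projective surfaces without any Hermitian metric
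of negative holomorphic sectional curvature. The closest existence result that we
know is due to Mohsen \cite{Mo}. He constructs complete intersections of large
degree and of dimension at most $n/3$ in $\PP^n$ on which the induced metric is
negatively curved. For surfaces this requires $n\ge 6$. In $\PP^3$ the induced
metric never works, because its curvature is positive in the asymptotic
directions. We know of no earlier example of a negatively curved smooth surface
in $\PP^3$, of any degree.

In Theorem \ref{main} we prove that \emph{negatively curved smooth surfaces exist
in every degree $d\ge 6$}. They fill a Euclidean open set of surfaces, and the
metric can be taken in the hyperplane class. Thus only $d=5$ remains undecided.
The proof does not use any of the results quoted above.

We degenerate to a union $X_0$ of two surfaces, each fibred in plane curves. The
double curve consists of several fibres, which all pass through a few conical
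points of $X_0$. On $X_0$ we construct a negatively curved metric which is
singular along the double curve. Such a singularity can be smoothed everywhere
except at the base points of the degeneration. We therefore place the base points
near the conical points, at a different scale on each component of the double
curve. At each scale the singularity then has to be removed along one component
only.

Several ideas are borrowed. Pushing base points towards multiple points, one
double curve at a time, is Duval's device \cite{Du}; see also \cite{Za}.
Degenerations to fibred surfaces and to cones are used in \cite{CZ, SZ}. That
negative curvature is preserved under sums of metrics goes back to \cite{GR, Wu}.
Adding a large multiple of a metric on the base of a fibration is the method of
\cite{Ch}.

In \S\ref{sec:convex} we express negative curvature as a linear inequality on
potentials, and treat curves. The metric on $X_0$ is built in
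\S\ref{sec:limit}. The smoothing is carried out in \S\ref{sec:smoothing}.

\section{Convex potentials}\label{sec:convex}

\subsection{Generalities on jets}
A \emph{jet} on a complex manifold $M$ is the $2$-jet at $t=0$ of a holomorphic
germ $f:(\C,0)\to M$. In local coordinates we put
\[N(f)=|f'(0)|+|f''(0)|^{1/2}.\]
Over a compact set, different coordinates give comparable gauges $N$, and we
patch them into one. The jet is \emph{zero} if $N=0$ and a \emph{unit jet} if
$N=1$. The unit jets over a compact set form a compact set. A \emph{jet of the
hypersurface} $\{F=0\}$, which may be singular, is a jet with $F\circ f=O(t^3)$.
A jet is \emph{vertical} for a holomorphic map $\pi$ if the jet of $\pi\circ f$
is zero.

For a smooth real function $\phi$ set
\[B_\phi(f)=\partial_t^2\partial_{\bar t}^2(\phi\circ f)(0).\]
This depends only on the jet of $f$ and on $dd^c\phi$. It is linear in $\phi$ and
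scales like $N^4$ under dilations of $t$. In this paper $\phi$ is called
\emph{convex} on a set of jets if $B_\phi\ge 0$ there, and \emph{strictly convex}
if $B_\phi>0$ on its nonzero members. If no set is specified, all jets are meant.

If $f'(0)=0$, then $B_\phi(f)$ is the Levi form of $\phi$ at the vector $f''(0)$.
If the Levi form is positive definite, normal coordinates give
\[B_\phi(f)=|\nabla_tf'|^2-R(f',\bar f',f',\bar f'),\]
where $R$ is the curvature tensor of $dd^c\phi$. Hence \emph{$\phi$ is strictly
convex if and only if $dd^c\phi$ is a K\"ahler metric of negative holomorphic
sectional curvature}.

The same terms apply to a \emph{weight} on a line bundle, that is, to the local
potentials $-\log\|\cdot\|^2$ of a metric. A weight can also be viewed as a
function on the punctured dual bundle with
$\phi(\zeta v)=\phi(v)+\log|\zeta|^2$. Throughout we write
\[\theta(\tau)=\tau+\tau^2 .\]

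\begin{lem}\label{basic}
\begin{enumerate}
\item[(a)] If $g$ is holomorphic, then $|g|^2$ is convex, and $B_{\theta(|g|^2)}$
vanishes only on the jets vertical for $g$. If $g$ has no zeros and
$\alpha\ne\beta$ are nonzero reals, then $|g|^{2\alpha}+|g|^{2\beta}$ has both
properties.
\item[(b)] Let $\phi$ be convex on a compact set $J$ of unit jets, and let $\psi$
be strictly convex on $J\cap\{B_\phi=0\}$. Then $\lambda\phi+\psi$ is strictly
convex on $J$ for all large $\lambda$.
\item[(c)] Let $\phi$ be strictly convex on the jets of $\{F=0\}$ over a compact
set $K\subseteq\{F=0\}$, and let $a>0$ be smooth. Then
$\phi+\lambda a|F|^2+\lambda'a^2|F|^4$ is strictly convex near $K$ for
$\lambda'\gg\lambda\gg 0$.
\item[(d)] If $\chi$ is the pull-back of a smooth function under a holomorphic
map $\pi$, then $B_{\chi\phi}=\chi B_\phi$ on the jets vertical for $\pi$.
\item[(e)] If $u$ is convex, or strictly convex, then so is $e^u$. If
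$u=\log|\zeta|^2+u_0(s)$ on $\C^*\times M$ with $u_0$ strictly convex, then
$e^{\alpha u}+e^{\beta u}$ is strictly convex for $0<\alpha<\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
We write derivatives along the germ. Part (a) follows from $B_{|g|^2}=|g''|^2$,
from $(g^2)''=2gg''+2g'^2$, and from
$(g^\alpha)''=\alpha g^\alpha(h''+\alpha h'^2)$ with $h=\log g$. Part (b) is
immediate by compactness. Over $\{F=0\}$ we have $B_{a^2|F|^4}=4a^2|F'|^4$, and
$B_{a|F|^2}=a|F''|^2$ when $F'=0$. So (c) follows by applying (b) twice. In (d),
$\chi\circ f$ is constant modulo $t^3$ and $\bar t^3$.

For (e), the chain rule gives
\[e^{-u}B_{e^u}(f)=|u_{tt}+u_t^2|^2+2u_{t\bar t}^2+B_u(f^*),\qquad
f^*(t)=f\big(t+u_t(0)t^2\big).\]
The jet $f^*$ is nonzero if $f$ is, which proves the first claim. In the second,
$B_{e^{\alpha u}}(f)=0$ forces $s'=0$ and then $s''=0$. Now (d) and (a) apply.
\end{proof}

\subsection{Singularities along a divisor}
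Let $D\subseteq M$ be a smooth divisor with local equation $s$, and let $n\ge 3$.
A function is \emph{$n$-smooth} if it is smooth off $D$ and has the form
$\Phi(x,|s|^{2/n})$ near $D$, with $\Phi(x,\tau)$ smooth on $M\times\R$. It is
then smooth on the local covers $s=\xi^n$, and it is $n'$-smooth for each multiple
$n'$ of $n$. We call such a function
\begin{itemize}
\item \emph{strictly $n$-convex} if it is strictly convex off $D$ and on these covers;
\item \emph{uniformly convex} if over each compact subset of $M$ there is $c>0$
with $B\ge cN^4$ off $D$;
\item \emph{proper} if $\Phi_\tau>0$ and $\Phi_{\tau\tau}>0$ on $D\times\{0\}$.
\end{itemize}
Consider a jet of $M\times\C$ at $\xi=0$ whose projection to $M$ is zero. On it
the function $\Phi(x,|\xi|^2)$ has
\begin{equation}\label{eq:proper}
B=\Phi_\tau|\xi''|^2+2\Phi_{\tau\tau}|\xi'|^4 .
\end{equation}
Since $n\ge3$, such jets over $D$ are jets of the cover. So a strictly
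$n$-convex function is proper. It is also uniformly convex.

\begin{lem}\label{cutoff}
Let $K\subseteq M\times\C$ be compact. Suppose that $\phi(x,\xi)$ is smooth near
$K$ and strictly convex on the jets over $K$ vertical for the projection to $M$.
Let $\chi\ge 0$ be smooth on $M$. Then there are $c,C>0$ such that over $K$
\[B_{\chi^4\phi}\ \ge\ c\,\chi^4N_\xi^4-CN^4,\]
where $N$ and $N_\xi$ are the gauges of the projections to $M$ and $\C$. The
constants are uniform on $C^4$-compact families of such functions $\phi$.
\end{lem}

\begin{proof}
By compactness and homogeneity, $B_\phi\ge c_1N_\xi^4-C_1N^4$. For $a,b\le 2$ we
have $\partial_t^a\partial_{\bar t}^b\chi^4=O(\chi^{4-a-b}N^{a+b})$ and
$\partial_t^a\partial_{\bar t}^b\phi=O((N+N_\xi)^{a+b})$. The Leibniz rule yields
\[B_{\chi^4\phi}\ge c_1(\chi N_\xi)^4-C_2\sum_{j=1}^4N^j(\chi N_\xi)^{4-j},\]
and Young's inequality finishes the proof.
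\end{proof}

We record two consequences, valid over any compact subset of $M$.
\begin{itemize}
\item[(A)] If $\phi$ is smooth or proper along each component of $D$, then
$B_{\chi^4\phi}\ge -CN^4$ off $D$.
\item[(B)] If $\phi$ is $n$-smooth and uniformly convex, then for small
$\delta>0$ the function $\phi+\delta\chi^4\theta(\|s\|^{2/n})$ is strictly
$n$-convex wherever $\chi>0$. Here $\|s\|$ is any smooth Hermitian norm of the
section defining $D$.
\end{itemize}

\begin{lem}\label{crossing}
Let $s_1,s_2$ be part of a coordinate system on $M$, and consider the cover
$s_i=\xi_i^n$, $n\ge 3$. Let $\phi=\Phi(x,|\xi_1|^2,|\xi_2|^2)$ with $\Phi$
smooth. If $\phi$ is strictly convex on each branch $\{\xi_i=0\}$, then it is
strictly convex on the jets of $\{\xi_1\xi_2=0\}$.
\end{lem}

\begin{proof}
Only jets $f$ at points with $\xi_1=\xi_2=0$ need attention. They satisfy
$\xi_1'\xi_2'=0$, say $\xi_1'=0$. Let $\hat f$ be the projection of $f$ to
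$\{\xi_1=0\}$. Since $|\xi_1|^2=\frac14|\xi_1''|^2|t|^4+O(|t|^5)$, we get
\[B_\phi(f)=B_\phi(\hat f)+\Phi_{\tau_1}|\xi_1''|^2 .\]
By \eqref{eq:proper} on the other branch, $\Phi_{\tau_1}>0$.
\end{proof}

\subsection{Convex potentials on curves}
A function on a nodal curve is called smooth, or strictly convex, if it is
continuous and has this property on the normalization. If the curve is
$\{s_1s_2=0\}$ in a smooth surface, a strictly convex $\phi$ has the extension
\begin{equation}\label{eq:node}
\phi(s_1,0)+\phi(0,s_2)-\phi(0,0),
\end{equation}
which is strictly convex on all jets of the surface near the node.

\begin{lem}\label{compactcurve}
Let $p_1,\ldots,p_k$, $k\ge 3$, be distinct ordinary smooth points of an
irreducible compact curve $E$, and let $\mathcal L$ be a line bundle of positive
degree. Assume either that $E$ is smooth, possibly with an orbifold point, or
that $E$ has one node and $\mathcal L=\cO_E(p_1+\dots+p_k)$. Then for some $n$
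there is a weight on $\mathcal L$ which is strictly $n$-convex along
$p_1+\dots+p_k$.

Given one more point $p_0$, we may further lower the values at $p_1,\ldots,p_k$
by any prescribed amounts, and replace $n$ by any sufficiently divisible integer,
without changing the value at $p_0$.
\end{lem}

\begin{proof}
On the normalization, let $g_i$ be a weight on $\mathcal L$ whose curvature is a
point mass at $p_i$. Put $h_{ij}=g_i-g_j$ and $\phi=\sum_{i<j}h_{ij}^2$. A
harmonic function $h$ satisfies $B_{h^2}=2|h_{tt}|^2$. Hence $\phi$ is convex off
the $p_i$. It is strictly convex wherever the Wronskian of the linearly
independent meromorphic differentials $\partial h_{12}$, $\partial h_{13}$ is
nonzero. At each of the finitely many other points, with local uniformizing
coordinate $s$, add a small multiple of $\theta(|s|^2)$ times a radial bump
function. Then $\phi$ is strictly convex off the $p_i$.

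Suppose that $E$ has a node. If every $h_{ij}$ takes equal values at its two
preimages, so does $\phi$, provided the bumps have small supports. Otherwise we
achieve this by adding a multiple of some $h_{ij}$.

Near $p_i$ choose the coordinate $s$ so that $g_i$ minus the mean of the other
$g_j$ is a positive multiple of $\sigma=\log|s|^2$. Then
$\phi=a\sigma^2+b\sigma+\phi_i$, with $a>0$ and $\phi_i$ smooth and convex. Fix a
small disc about $p_i$, an annulus surrounding it, and a cutoff function which is
$1$ on the disc and drops to $0$ across the annulus. Its support should avoid
$p_0$ and the node. As $\gamma\to0$, the convex functions
\[2\gamma^{-2}(e^{\gamma\sigma}-1-\gamma\sigma),\qquad
\gamma^{-1}(e^{\gamma\sigma}-1),\qquad e^{\gamma\sigma}-1\]
tend to $\sigma^2$, $\sigma$ and $0$, with all derivatives, on the annulus. Take
for $1/\gamma$ a large integer. Using the cutoff, we may then replace on the disc
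any given positive multiple of one of these limits by the same multiple of the
corresponding function. This preserves strict convexity outside the disc and
convexity inside it.

First replace $\sigma^2$. Next add $\mu g$, where $g=\frac1k\sum g_i$ and $\mu$ is
so large that the coefficient of $\sigma$ becomes positive at every $p_i$. In the
nodal case $g$ descends to $E$: up to a constant, it is the logarithm of the
squared modulus of the section defining $\sum p_i$. Now replace $\sigma$ and
divide by $\mu$. We obtain a weight on $\mathcal L$ which is $n$-smooth for all
sufficiently divisible $n$. The third replacement lowers its value at $p_i$ by
any given amount. Finally, add a small multiple of $\theta(|s|^{2/n})$ times the
cutoff. This makes the weight strictly $n$-convex and does not change its values
at the $p_i$.
\end{proof}

Note that a plane curve of degree at least $3$ whose only singularity is one node
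is irreducible.

\begin{lem}\label{affinecurve}
Let $E\subseteq\C^2$ be a curve of degree $k\ge3$, smooth or with one node, and
transversal to the line at infinity. On its ends use a linear coordinate $x$ with
simple poles, and let $N_*$ be the gauge of the coordinate $\log x$. Suppose that
$\phi$ is smooth on $E$ and that $B_\phi\ge c|x|^\alpha N_*^4$ near infinity, with
$c,\alpha>0$. Then some strictly convex function on $E$ equals $\phi$ outside a
compact set.
\end{lem}

\begin{proof}
Let $h_{ij}$ be as above, for the $k$ points at infinity. As $k-1\ge 2$, some
nonconstant linear combination $h$ of them descends to $E$. By Lemma
\ref{basic}(a), $\cosh(\beta h)$ is convex, and strictly so off the finitely many
critical points of $h$. Adding bumps as before gives a strictly convex function
$\phi_1$ on $E$. For small $\beta>0$, its derivatives in the coordinate $\log x$
are $O(|x|^{\alpha/2})$. For large $\lambda$ the sum $\phi+\lambda\phi_1$ is
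strictly convex. Cut off $\lambda\phi_1$ on $R\le|x|\le 2R$. The error is
$O(R^{\alpha/2})N_*^4$, which $B_\phi$ absorbs when $R$ is large.
\end{proof}

\section{A reducible surface with conical points}\label{sec:limit}

\subsection{The limit surface}
Fix $d\ge 6$, and write
\[d=2m+e,\qquad e\in\{0,1\},\qquad k=m+e .\]
Thus $k\ge m\ge3$. Let $(x:y:z:w)$ be coordinates on $\PP^3$. Choose a general
form $P(x,y,z)$ of degree $k$, and then a general form $Q(x,y,z,w)$ of degree
$m$. Factor $p=P(x,y,0)$ as $\ell_1\cdots\ell_k$, where $\ell_j(1,a_j)=0$ and the
$a_j$ are distinct. Put
\[F_\eps=x^eQ-P(x,y,\eps z),\qquad Y_1=\{Q=0\},\qquad Y_2=\{F_0=0\},\]
and $X_0=Y_1\cup Y_2$. The double curve $D=Y_1\cap Y_2$ is the union of the plane
curves $D_j=\{Q=\ell_j=0\}$. They all pass through the set
$V=\{x=y=Q=0\}$ of \emph{vertices}, which consists of $m$ distinct points with
$z\ne0$.

Near a vertex we set $z=1$, regard weights as functions, and use $(x,y,q)$ with
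$q=Q$ as local coordinates. There $X_0$ coincides with the cone
\[\Gamma=\Gamma_1\cup\Gamma_2\subseteq\C^3,\qquad
\Gamma_1=\{q=0\},\quad\Gamma_2=\{x^eq=p\}.\]
It is invariant under the action $\zeta\cdot(x,y,q)=(\zeta x,\zeta y,\zeta^mq)$
of $\C^*$. Off the origin, $\Gamma_1$ and $\Gamma_2$ are smooth and meet
transversally along the lines $L_j$ spanned by $b_j=(1,a_j,0)$. The quotients
$C_i=(\Gamma_i\setminus0)/\C^*$ are rational curves, and $C_2$ has one orbifold
point if $e=1$.

For $c=(x,y,q)\in\Gamma\setminus0$ consider the plane curve of degree $m$
\[E_c=\{(\zeta:z:w)\mid Q(\zeta x,\zeta y,z,w)=\zeta^mq\}.\]
It is transversal to the line $\zeta=0$. We also need the affine surface
\[A=\{q\,(x^eq-P(x,y,1))=1\}\subseteq\C^3 .\]

\begin{lem}\label{general}
\begin{enumerate}
\item[(i)] $A$ is smooth, and each fibre of $q:A\to\C^*$ is smooth or has one node.
\item[(ii)] Each $E_c$ is smooth or has one node, and $E_{b_j}\cong D_j$ is smooth.
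\item[(iii)] Off $V$, the surfaces $Y_1$ and $Y_2$ are smooth and transversal.
\end{enumerate}
\end{lem}

\begin{proof}
The ternary forms of a given degree whose curves are neither smooth nor
one-nodal have codimension at least $2$. The fibres in (i) are given by
$P(x,y,1)-qx^e+1/q$. This is a general translate of a fixed curve in the space of
polynomials, so it misses the bad set. Generality of the constant term makes $A$
smooth.

If $(x,y)\ne0$, the equation of $E_c$ runs through all ternary forms of degree
$m$ as $Q$ varies. Modulo $\C^*$ the point $c$ depends on one parameter. If
$(x,y)=0$, the curve $E_c$ is smooth. This gives (ii).

Smoothness in (iii) follows from Bertini's theorem, except when $e=1$ along the
line $x=y=0$, where $dF_0=Q\,dx$. Transversality follows from the smoothness of
the $D_j$.
\end{proof}

\subsection{A weight off the vertices}
Apply Lemma \ref{compactcurve} to $C_1$ and $C_2$, with the marked points
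$b_1,\ldots,b_k$, and lower the values at these points until they agree. We get
a continuous function $u$ on $\Gamma\setminus0$ with
$u(\zeta\cdot c)=u(c)+\log|\zeta|^2$, which is a strictly $n$-convex weight on
each $C_i$. We fix $u$ and $n$. The function $u(x,y,Q)$ is a weight on $\cO(1)$
over $X_0\setminus V$, also denoted by $u$.

On $\C^3$ let
\[\rho=\big((|x|^2+|y|^2)^m+|q|^2\big)^{1/2m},\qquad\text{so that}\quad
\rho(\zeta\cdot c)=|\zeta|\rho(c).\]
A \emph{shell} is a set $\{r\le\rho\le2r\}$. Fix a smooth function
$\chi:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and
put $\chi_r=\chi(\rho/r)$. For a jet $f$ at $c\ne0$ let
$N_*(f)=N(\rho(c)^{-1}\cdot f)$.

\begin{prop}\label{top}
There are an integer $\lambda>0$ and a continuous weight $\psi$ on $\cO(1)$ over
$X_0\setminus V$, smooth on each $Y_i\setminus V$, such that
$\phi_0=\lambda u+\psi$ is strictly $n$-convex along $D$ on each
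$Y_i\setminus V$. At each vertex, the functions $c\mapsto\psi(r\cdot c)$ on
$\Gamma_i\cap\{1\le\rho\le2\}$ stay bounded with all derivatives as $r\to0$.
\end{prop}

\begin{proof}
Fix $i$ and $c\in\Gamma_i\setminus0$. Take a small disc
$c(s)=(x(s),y(s),q(s))$ in $\Gamma_i$, centred at $c$, transversal to the orbit
and invariant under the stabilizer of $c$. Let $Z$ be the total space of the
family $E_{c(s)}$. It maps to $Y_i$ by
\[(s,\zeta:z:w)\longmapsto(\zeta x(s):\zeta y(s):z:w).\]
Off $\{\zeta=0\}$ this is the quotient by a free action of the stabilizer. The
divisor $\{\zeta=0\}$ consists of $m$ sections, one over each vertex. Near such a
section $(s,\zeta)$ are coordinates, and the map reads $\zeta\cdot c(s)$. In
particular, $Z$ is smooth.

Lemma \ref{compactcurve} gives a weight on $\cO_{E_c}(1)$ which is strictly
$n_c$-convex along $\{\zeta=0\}$. Extend it to $Z$: independently of $s$ near the
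sections, by \eqref{eq:node} near the node, and smoothly elsewhere. After
shrinking the disc, the extension is strictly convex on the jets vertical for
$s$, also on the covers $\zeta=\eta^{n_c}$. Average it over the stabilizer.

Finitely many such discs cover $C_i$. We arrange that each $b_j$ is covered only
by the disc centred there, and we use the same weight on $E_{b_j}$ for $i=1,2$. A
partition of unity on $C_i$ now gives a weight $\psi$ which is continuous across
$D$. By Lemma \ref{basic}(d), it is strictly convex on vertical jets off the
sections. Let $n'$ be a common multiple of the $n_c$ in use. At each vertex add a
small multiple of $(1-\chi_r)\theta(\rho^{2/n'})$, with $r$ small and fixed. Then
$\psi$ is strictly convex on vertical jets of the covers $\zeta=\eta^{n'}$ as
well. Near the sections it is a smooth function of $s$, $\zeta$ and
$|\zeta|^{2/n'}$, which proves the last assertion.

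Pass also to the covers $s=\xi^n$ over the points $b_j$. Up to a pluriharmonic
function, $u$ is then a strictly convex function of the base coordinate, $s$ or
$\xi$. So $B_u$ extends continuously across the sections, is nonnegative, and
vanishes only on vertical jets. Lemma \ref{basic}(b), applied on finitely many
compact pieces of these covers, provides $\lambda$.
\end{proof}

\subsection{Removing the singularities one at a time}
Call a weight over $X_0\setminus V$ \emph{admissible} if it is continuous and, on
each $Y_i\setminus V$, uniformly convex and $\nu$-smooth along $D$ for some $\nu$.

\begin{prop}\label{windows}
There are an admissible weight $\phi$ on $\cO(\lambda+1)$, small radii
$r_1>\dots>r_k>0$, and constants $c_0\in\R$, $\delta>0$, $0<\gamma<1/4$, such that
at each vertex:
\begin{enumerate}
\item[(i)] near the circle $L_j\cap\{\rho=r_j\}$, $\phi$ is the restriction of a
smooth strictly convex function on an open subset of $\C^3$;
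\item[(ii)] near the vertex, $\phi=c_0+\delta(e^{2\gamma u}+e^{3\gamma u})$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: homogeneous models.} Let $1/\gamma$ be an integer greater than $4$.
For $1\le j\le k+1$ we define a continuous function $S>0$ on $\Gamma\setminus0$,
homogeneous of degree $2\gamma$, and set $T_j=S^2+S^3$.

For $j=k+1$ take $S=e^{\gamma u}$.

If $j\le k$ and $k\ge4$, take $S=e^{\gamma u_j}$. Here $u_j$ is constructed like
$u$, but with only the $k-1$ marked points $b_l$, $l\ne j$. We first normalize it
by $u_j(b_j)=0$ on both components, and then match the values at the other $b_l$.

If $j\le k=3$, then $d=6$, and $(x,y)$ identifies each $\Gamma_i$ with $\C^2$.
Take $S=\sum_{l\ne j}|\ell_l|^{2\gamma}$.

In every case $S^2$ and $S^3$ are convex on each $\Gamma_i$. They are proper along
$L_l$ for $l\ne j$, and smooth along $L_j$ if $j\le k$. Their sum is strictly
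convex on the corresponding covers, hence uniformly convex. In the first two
cases this follows from Lemma \ref{basic}(e). In the third,
$S=|\xi|^2+|\eta|^2$ in the local coordinates $(\xi,\eta)\ne0$ given by the two
functions $\ell_l^\gamma$. After a unitary change we may assume $\xi\eta\ne0$ at
the point considered. Now $S^2$ and $S^3$ are sums of squared moduli of monomials,
among them $\xi^2,\eta^2,\xi^3,\eta^3$, and Lemma \ref{basic}(a) applies.

Rescaling to the shell $\{1\le\rho\le2\}$, we obtain
\begin{equation}\label{eq:gain}
B_{T_j}\ge c\,\rho^{6\gamma}N_*^4\qquad\text{for }\rho\le1 .
\end{equation}
In the same way (A) shows that $T=T_j$ satisfies
\begin{equation}\label{eq:loss}
B_{\chi_r^4T}\ge-Cr^{\alpha}N_*^4\qquad\text{on }\{r\le\rho\le2r\}
\end{equation}
for all small $r$, with $\alpha=4\gamma$ and $C$ independent of $r$.

\emph{Step 2: removing the pole.} We work at all vertices at once, with the same
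constants. As $\gamma_0\to0$, the function $\gamma_0^{-1}(e^{\gamma_0\phi_0}-1)$
tends to $\phi_0$ with all derivatives on the covers of a fixed shell. It is
strictly $n$-convex by Lemma \ref{basic}(e). Patching the two functions on that
shell, for small $\gamma_0$, gives an admissible weight equal to $c_0+T_0$ near
each vertex. Here $c_0=-\gamma_0^{-1}$ and
$T_0=\gamma_0^{-1}e^{\gamma_0\phi_0}$. We have
\[T_0(r\cdot c)=\gamma_0^{-1}\,r^{2\gamma_0\lambda}\,
e^{\gamma_0\lambda u(c)}\,e^{\gamma_0\psi(r\cdot c)} .\]
The function $e^{\gamma_0\lambda u}$ is proper. By Proposition \ref{top}, the last
factor varies in a compact family of smooth positive functions. So Lemma
\ref{cutoff} shows that $T_0$ satisfies \eqref{eq:loss}, with
$\alpha=2\gamma_0\lambda$.

\emph{Step 3: passing from $T_{j-1}$ to $T_j$.} Suppose that an admissible weight
equals $c_0+\delta_{j-1}T_{j-1}$ on $\{\rho\le2r\}$, where $T_{j-1}$ satisfies
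\eqref{eq:loss} with some $\alpha>0$. Form $T_j$ with a new exponent $\gamma$ such
that $6\gamma<\alpha$, and add $\delta_j(1-\chi_r)^4T_j$. By (A), the weight stays
admissible if $\delta_j>0$ is small. Next replace $T_{j-1}$ by
$\chi_{r'}^4T_{j-1}$, with $r'\ll r$. On the shell $\{r'\le\rho\le2r'\}$,
\eqref{eq:gain} and \eqref{eq:loss} give
\[B\ge\big(c\,\delta_j\,r'^{\,6\gamma}-C\delta_{j-1}\,r'^{\,\alpha}\big)N_*^4 ,\]
and the coefficient is positive for small $r'$. The new weight is admissible and
equals $c_0+\delta_jT_j$ on $\{\rho\le r'\}$. Put $r_j=r'/2$, and make all further
changes inside $\{\rho<r_j/2\}$. After the step $j=k+1$ we have (ii).

It remains to check (i). Let $k\ge4$. Near $L_j\setminus 0$ use the coordinates
$x$, $s_1=q/x^m$ and $s_2=F_0/x^k$. By \eqref{eq:node}, $u_j$ extends as
$\log|x|^2$ plus a strictly convex function of $(s_1,s_2)$. By Lemma
\ref{basic}(e), the resulting extension of $T_j$ is strictly convex. If $k=3$,
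then near $L_j\setminus0$ the function $T_j$ is a strictly convex function of
$(x,y)$. In this case we add to the weight a small multiple of $\theta(|q|^2)$,
times a bump function equal to $1$ near the circle.
\end{proof}

\section{Smoothing and negative curvature}\label{sec:smoothing}

\subsection{The degeneration}
Choose a binary form $\Psi(x,y)$ of degree $d$ with
$\Psi(1,a_j)=(\rho(b_j)/r_j)^d$ for all $j$, and put $G=z^d+\Psi$. At each vertex,
$G$ has $d$ zeros on the circle $L_j\cap\{\rho=r_j\}$. By B\'ezout's theorem, these
$md$ points are all the zeros of $G$ on $D_j$. For $\eps>0$ consider the surface
of degree $d$
\begin{equation}\label{eq:X}
X_\eps=\{\,Q\,F_\eps=\eps^d\,G\,\}.
\end{equation}
Note that on $X_\eps$ the forms $Q$ and $F_\eps$ vanish only where $G$ does.

\subsection{Filling in the vertices}\label{ssec:cap}
We work in $\C^3$, where $F_\eps=x^eq-P(x,y,\eps)$. Put
\[\kappa=|q/\rho^m|^{2/n},\qquad\kappa_\eps=|F_\eps/\rho^k|^{2/n},\qquad
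M_\eps=\{\xi_1^n=q,\ \xi_2^n=F_\eps\}\subseteq(\C^3\setminus0)\times\C^2 .\]
The cover $M_0$ is smooth. There is a smooth function $U(c,\tau_1,\tau_2)$ on
$(\C^3\setminus0)\times\R^2$ with
\[U(\zeta\cdot c,\tau)=U(c,\tau)+\log|\zeta|^2,\qquad
U(c,\kappa,\kappa_0)=u(c)\quad\text{on }\Gamma\setminus0 .\]
Indeed, near $L_j$ one adds the expressions for $u$ on the two branches and
subtracts $u|_{L_j}$, as in \eqref{eq:node}. Elsewhere $u$ extends smoothly, and
one patches by an invariant partition of unity.

By Lemma \ref{crossing}, on a slice to the orbits in $M_0$ this function is
strictly convex on the jets of $\{\xi_1\xi_2=0\}$. By Lemma \ref{basic}(c), we can
add multiples of $\tau_1\tau_2$ and $\tau_1^2\tau_2^2$ to $U$ to make it strictly
convex on all jets of the slices near $\{\xi_1\xi_2=0\}$. We do so and set
\[S_\eps=\exp\big(\gamma\,U(c,\kappa,\kappa_\eps)\big),\qquad\text{so that}\quad
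S_\eps(r\cdot c)=r^{2\gamma}S_{\eps/r}(c).\]
Here $\gamma$ is the exponent in Proposition \ref{windows}(ii). Fix $\beta>0$ with
$1/\beta$ an integer and $k\beta<2\gamma$.

\begin{prop}\label{cap}
Let $r_0>0$ be so small that $|\Psi|\le1/2$ on the coordinate ball
$\{\rho\le2r_0\}$. For small $\eps$ there is a smooth function $\Pi_\eps$ near
$X_\eps\cap\{\rho\le2r_0\}$, strictly convex on the jets of $X_\eps$, such that
for $\rho\ge r_0/2$
\[\Pi_\eps=S_\eps^2+S_\eps^3+\mathcal R_\eps,\qquad
\mathcal R_\eps=\mu_0S_\eps+\mu_1|q|^{2\beta}+\mu_2|F_\eps|^{2\beta}.\]
The constants $\mu_0,\mu_1,\mu_2$ tend to $0$ with $\eps$.
\end{prop}

\begin{proof}
By Lemma \ref{basic}(e), over a conical neighbourhood of $\Gamma\setminus0$ all
positive powers of $S_0$ are convex on $M_0$, and $S_0+S_0^2$ is strictly convex.
Let $W$ be a smaller closed conical neighbourhood.

Over $\{1\le\rho\le2\}$ the $M_\eps$ form a smooth holomorphic family for small
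$\eps$. So each unit jet of $M_\eps$ is within $O(\eps)$ of a jet of $M_0$.
Moreover, the $S_\eps$ are the restrictions to $M_\eps$ of one smooth function on
$(\C^3\setminus0)\times\C^2$. Rescale the shell $\{R\le\rho\le2R\}$ and use this
with $\eps=1/R$. For $0\le\eta\le1$ and large $R$ we get
\[B_{S_1+S_1^2+\eta S_1^3}\ge\big(cR^{2\gamma}-CR^{6\gamma-1}\big)N_*^4\]
on that shell in $W$, off $\{qF_1=0\}$. Since $\gamma<1/4$, there are $R_0$ and
$c'>0$ with
\begin{equation}\label{eq:outer}
B_{S_1+S_1^2+\eta S_1^3}\ge c'\rho^{2\gamma}N_*^4\qquad\text{on }
W\cap\{\rho\ge R_0,\ qF_1\ne0\}.
\end{equation}

Rescaling by $1/\eps$ turns $X_\eps\cap\{\rho\le2r_0\}$ into
\[A_\eps=\{qF_1=1+\eps^d\Psi,\ \ \rho\le2r_0/\eps\}.\]
On $A_\eps$, and on $A=\{qF_1=1\}$, we have $1/2\le|qF_1|\le3/2$. After enlarging
$R_0$, the parts of all these surfaces with $\rho\ge R_0$ therefore lie in the
region \eqref{eq:outer}.

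The function $\Theta=\chi_{R_0}(S_1+S_1^2)$ is smooth on $A$ and strictly convex
outside a compact set $K$. The fibres of $q:A\to\C^*$ are plane curves of degree
$k$ with leading form $p$, and $\rho\asymp|x|$ on their ends. So Lemma
\ref{affinecurve} applies to $\Theta$ on each fibre meeting $K$. Extend the
resulting function to $A$, by \eqref{eq:node} near a node and by $\Theta$ outside a
compact set. The extension is strictly convex on the vertical jets along that
fibre, hence along all nearby fibres. Over $\C^*\setminus q(K)$ we use $\Theta$
itself. A partition of unity on $\C^*$ and Lemma \ref{basic}(d) yield a compactly
supported $\Theta'$ such that $\Theta+\Theta'$ is strictly convex on all vertical
jets of $A$. Extend $\Theta'$ smoothly to $\C^3$, with support in
$\{\rho<R_1\}$, where $R_1>2R_0$.

The function $H=|q|^{2\beta}+|F_1|^{2\beta}$ is convex off $\{qF_1=0\}$. On $A$ it
equals $|q|^{2\beta}+|q|^{-2\beta}$, so among the jets of $A$, $B_H$ vanishes only
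on the vertical ones. By Lemma \ref{basic}(b), there is $\mu>0$ such that
$\Theta+\Theta'+\mu H$ is strictly convex on $A\cap\{\rho\le R_1\}$. Put
\[\Xi_\eps=\Theta+\Theta'+\mu H+\eps^{2\gamma}\chi_{R_0}S_1^3 .\]
For small $\eps$, this function is strictly convex on the jets of $A_\eps$. For
$\rho\le R_1$ this holds by compactness, and for $\rho\ge R_1$ by
\eqref{eq:outer}. Now $\Pi_\eps(c)=\eps^{4\gamma}\,\Xi_\eps(\eps^{-1}\cdot c)$ has
the required form, with
\[\mu_0=\eps^{2\gamma},\qquad\mu_1=\mu\eps^{4\gamma-2m\beta},\qquad
\mu_2=\mu\eps^{4\gamma-2k\beta}.\qedhere\]
\end{proof}

\subsection{Negatively curved surfaces in $\PP^3$}

\begin{prop}\label{glue}
For small $\eps>0$ there is a smooth weight on $\cO(\lambda+1)$ over a
neighbourhood of $X_\eps$ which is strictly convex on the jets of $X_\eps$.
\end{prop}

\begin{proof}
Let $\phi$ be as in Proposition \ref{windows}. Choose a multiple $\nu$ of $n$ and
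of $1/\beta$ such that $\phi$ is $\nu$-smooth. Fix a smooth Hermitian metric on
$\cO(1)$ with $\|z\|=1$ near $V$, and put
\[\tau^\eps=(\tau_1^\eps,\tau_2^\eps)=\big(\|Q\|^{2/\nu},\|F_\eps\|^{2/\nu}\big).\]

We first extend $\phi$. There is a weight $\Phi(X,\tau)$, smooth in
$X\in\PP^3\setminus V$ and $\tau\in\R^2$, with $\Phi(X,\tau^0)=\phi$ on
$X_0\setminus V$, such that:
\begin{itemize}
\item $\Phi$ is independent of $\tau$ near $X_0\cap\{G=0\}$;
\item $\Phi$ is strictly convex in $X$ near $D\cap\{G=0\}$;
\item $\Phi(X,\tau^\eps)=c_0+\delta(S_\eps^2+S_\eps^3)$ on small punctured balls
$\{0<\rho\le2r_0\}$ about the vertices, with $r_0$ as in Proposition \ref{cap}.
\end{itemize}
Indeed, Proposition \ref{windows} and \S\ref{ssec:cap} give such extensions near
$D\cap\{G=0\}$ and near $V$. At other points of $D$ we add the expressions for
$\phi$ on the two branches and subtract $\phi|_D$. Off $D$ we take any smooth
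extension independent of $\tau$. Then we patch by a partition of unity.

We may assume that $\|z\|=1$ on the balls. Choose a neighbourhood $O$ of
$X_0\cap\{G=0\}$ whose closure misses the balls. We take it so small that $\Phi$
is independent of $\tau$ near $\overline O$, and $B_\Phi\ge cN^4$ on the jets of
$X_0$ over $\overline O$, for some $c>0$. Let $\chi_0\ge0$ be a smooth function on
$\PP^3$ which vanishes near $\{G=0\}$, is positive on $X_0\setminus O$, and equals
$1$ on the balls. For $\delta'>0$ put
\[\Lambda_\eps=\delta'\chi_0^4\,\big(\theta(\tau_1^\eps)+\theta(\tau_2^\eps)\big).\]
For $\eps>0$ this function is smooth near $X_\eps$, and it is convex on the balls.
By Lemma \ref{cutoff}, $B_{\Lambda_\eps}\ge-C\delta'N^4$ with $C$ independent of
$\eps$. Fix $\delta'$ so small that $C\delta'<c$, and that $\phi+\Lambda_0$ is
strictly $\nu$-convex on each $Y_i$ outside $O$ and the balls $\{\rho<r_0\}$. The
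latter is possible by (B).

Define
\[\phi_\eps=\begin{cases}
c_0+\delta\,\Pi_\eps+\Lambda_\eps&\text{on the balls }\{\rho\le r_0\},\\
\Phi(X,\tau^\eps)+\delta(1-\chi_{r_0})\mathcal R_\eps+\Lambda_\eps&\text{elsewhere,}
\end{cases}\]
where the term with $\mathcal R_\eps$ is zero outside the balls
$\{\rho\le 2r_0\}$. For small $\eps$ this is a smooth weight near $X_\eps$. By
Proposition \ref{cap}, it is strictly convex on the jets of $X_\eps$ in
$\{\rho\le r_0\}$.

Suppose that the assertion fails for a sequence $\eps\to0$. Then there are
nonzero jets $f_\eps$ of $X_\eps$ with $B_{\phi_\eps}(f_\eps)\le0$. We may assume
that $f_\eps(0)$ tends to a point $X\in X_0$, which lies outside the balls
$\{\rho<r_0\}$.

Assume that $X\in O$. Normalize the $f_\eps$ to be unit jets. A subsequence tends
to a unit jet of $X_0$, and along it
$\liminf B_{\phi_\eps}(f_\eps)\ge c-C\delta'>0$. This is a contradiction.

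Assume that $X\notin O$. Then $G(X)\ne0$. Work in an affine chart about $X$ and
fix a branch of $G^{1/\nu}$. By \eqref{eq:X}, $f_\eps$ lifts to a jet in
$\C^3\times\C^2$ which satisfies, modulo $t^3$,
\[\xi_1^\nu=Q,\qquad\xi_2^\nu=F_\eps,\qquad\xi_1\xi_2=\eps^{d/\nu}G^{1/\nu}.\]
Normalize the lifts to be unit jets. A subsequence tends to a unit jet $f$ of the
divisor $\{\xi_1\xi_2=0\}$ in the smooth cover $\{\xi_1^\nu=Q,\ \xi_2^\nu=F_0\}$.
Written as a function of the point and of $(\xi_1,\xi_2)$, the weight $\phi_\eps$
is smooth and depends on $\eps$ only through $\mu_0,\mu_1,\mu_2$. So it converges
with all derivatives, and its limit has $B(f)\le0$. On the two branches
$\{\xi_i=0\}$ this limit is the pull-back of $\phi+\Lambda_0$, which is strictly
convex there. This contradicts Lemma \ref{crossing}.
\end{proof}

\begin{thm}\label{main}
For every $d\ge6$ there is a nonempty Euclidean open subset of
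$|\cO_{\PP^3}(d)|$ whose members are smooth surfaces carrying a K\"ahler metric of
negative holomorphic sectional curvature in the hyperplane class.
\end{thm}

\begin{proof}
Fix $\eps$ and $\phi_\eps$ as in Proposition \ref{glue}. If surfaces of degree $d$
tend to $X_\eps$, every limit of their unit jets is a unit jet of $X_\eps$. Hence
$\phi_\eps$ is strictly convex on the jets of every surface $X$ close enough to
$X_\eps$. When $X$ is smooth, the curvature form of the weight
$\phi_\eps/(\lambda+1)$ on $\cO_X(1)$ is the required metric.
\end{proof}

In particular we recover the existence theorem of \cite{CZ}, together with a
bound on the cusps of curves.

\begin{cor}
Every surface $X$ as in Theorem \ref{main} is Kobayashi hyperbolic. Moreover,
there is $c>0$ such that every nonconstant map $f:C\to X$ from a smooth
projective curve of genus $g$ satisfies
\[2g-2\ \ge\ c\deg f^*\cO_X(1)+\sum_{a\in C}\operatorname{ord}_a(df).\]
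\end{cor}

\begin{proof}
The first claim follows from the Ahlfors--Schwarz lemma. The second is the
Gauss--Bonnet formula for the pulled back metric, whose curvature is bounded above
by a negative constant depending only on the metric of $X$; cf.\ \cite[\S 8]{De}.
\end{proof}

\begin{rems}
(i) Holomorphic sectional curvature cannot be replaced by bisectional curvature in
Theorem \ref{main}. Negative bisectional curvature would make the cotangent bundle
ample, whereas a smooth surface in $\PP^3$ has no nonzero symmetric differentials
\cite{Sa}.

(ii) We do not know whether a smooth quintic surface can be negatively curved. For
$d=5$ our construction would have $m=2$. The curves $E_c$ would be conics with two
marked points, and Lemma \ref{compactcurve} fails for them.
\end{rems}

\begin{thebibliography}{CHLX}

\bibitem[Ch]{Ch} C.-K.~Cheung. Hermitian metrics of negative holomorphic sectional
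curvature on some hyperbolic manifolds. Math.\ Z.\ {\bf 201} (1989), 105--119.

\bibitem[CZ]{CZ} C.~Ciliberto, M.~Zaidenberg. Scrolls and hyperbolicity.
Internat.\ J.\ Math.\ {\bf 24} (2013).

\bibitem[CHLX]{CHLX} T.~Cui, L.~Hou, J.~Liu, S.-Y.~Xie. A symmetry method for key
vanishing lemmas and the $2$-jet Riemann--Roch thresholds. arXiv:2606.19155.

\bibitem[De]{De} J.-P.~Demailly. Algebraic criteria for Kobayashi hyperbolic
projective varieties and jet differentials. In: Algebraic geometry, Santa Cruz
1995. Proc.\ Sympos.\ Pure Math.\ {\bf 62}, Part 2 (1997), 285--360.

\bibitem[Du]{Du} J.~Duval. Une sextique hyperbolique dans $\PP^3(\C)$. Math.\ Ann.\
{\bf 330} (2004), 473--476.

\bibitem[GR]{GR} H.~Grauert, H.~Reckziegel. Hermitesche Metriken und normale
Familien holomorpher Abbildungen. Math.\ Z.\ {\bf 89} (1965), 108--125.

\bibitem[GHX]{GHX} B.~Guo, L.~Hou, S.-Y.~Xie. Entire curves on surfaces of log
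general type. arXiv:2612.24584.

\bibitem[Mo]{Mo} J.-P.~Mohsen. Construction of negatively curved complete
intersections. Duke Math.\ J.\ {\bf 171} (2022), 1843--1878.

\bibitem[Sa]{Sa} F.~Sakai. Symmetric powers of the cotangent bundle and
classification of algebraic varieties. In: Algebraic geometry, Copenhagen 1978.
Lecture Notes in Math.\ {\bf 732} (1979), 545--563.

\bibitem[SZ]{SZ} B.~Shiffman, M.~Zaidenberg. New examples of hyperbolic surfaces in
$\PP^3$. Funct.\ Anal.\ Appl.\ {\bf 39} (2005), 76--79.

\bibitem[Wu]{Wu} H.~Wu. A remark on holomorphic sectional curvature. Indiana Univ.\
Math.\ J.\ {\bf 22} (1973), 1103--1108.

\bibitem[XZ]{XZ} S.-Y.~Xie, S.~Zhao. Kobayashi hyperbolicity of general surfaces via
the Poincar\'e problem. arXiv:2609.06644.

\bibitem[Za]{Za} M.~Zaidenberg. Stability of hyperbolic embeddedness and
construction of examples. Math.\ USSR Sbornik {\bf 63} (1989), 351--361.

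\end{thebibliography}
\end{document}
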